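\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{Tr}

\begin{document}

\title[Two-sided eigenvalue bounds]{Two-sided eigenvalue bounds for Schr\"odinger operators with complex potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine which sequences in $\C\setminus[0,\infty)$ occur among the eigenvalues of $-d^2/dx^2+V$ with a complex potential $V\in L^p(\R)$, $2<p<\infty$. More precisely, we compute up to a constant factor the infimum of $\int|V|^p$ over all potentials having a prescribed sequence of eigenvalues. The lower bound is a new Lieb--Thirring inequality, and the upper bound shows that only its constant can be improved. The formula fails for $1<p\leq2$. For $d\geq2$ and $p>d$ we characterize the bounded sequences of eigenvalues $E_j$ up to errors $o(\dist(E_j,[0,\infty)))$.
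\end{abstract}

\maketitle

\section{Introduction and main results}

Let $V\in L^p(\R^d)$ be complex-valued, where $\max\{1,d/2\}<p<\infty$, and write $p=\gamma+d/2$. The spectrum of $-\Delta+V$ in $\Omega:=\C\setminus[0,\infty)$ is discrete \cite[Prop.~B.2]{Fr}. We denote by $\E(V)$ the sequence of eigenvalues in $\Omega$, each listed as often as its algebraic multiplicity indicates, and we put
$$
\delta(z):=\dist(z,[0,\infty)) \,.
$$
This paper is about the restrictions that the $L^p$-norm of $V$ imposes on $\E(V)$.

Many such restrictions have been found, starting with \cite{AAD,FrLaLiSe,DeHaKa,FrSa}. Frank \cite{Fr} proved that for $\gamma\geq1/2$ each eigenvalue obeys
\begin{equation}\label{eq:frank}
\delta(E)^{\gamma-1/2}|E|^{1/2}\leq C\int_{\R^d}|V|^{\gamma+d/2}\,dx \,,
\end{equation}
and that $\sum_j\delta(E_j)^{\gamma+d/2}<\infty$ along every bounded sequence of eigenvalues. Refining \cite{FrLaLiSe,DeHaKa}, B\"ogli \cite{Bo2} showed that for $\gamma\geq1$ and continuous, non-increasing, integrable $f>0$,
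\begin{equation}\label{eq:boegli}
\sum_{E\in\E(V)}\frac{\delta(E)^{\gamma+d/2}}{|E|^{d/2}}\, f\Big(\ln\frac{|E|}{\delta(E)}\Big)\leq C_f\int_{\R^d}|V|^{\gamma+d/2}\,dx \,.
\end{equation}
Several bounds of this kind are known to be best possible among bounds of the same form \cite{BoCu,BoPe,BoSt,Cu,GoSt}. As Cuenin and Frank \cite{CuFr} point out, however, it has not been clear what form the Lieb--Thirring inequality \cite{LT} ought to take for complex potentials.

We approach this question through the inverse problem. Sequences in $\Omega$ may be finite or infinite and are regarded as sets with multiplicities. Thus $Z\subset Z'$ takes multiplicities into account, and in $Z+Z'$ multiplicities are added. For $d=1$ let
$$
I_\gamma(Z):=\inf\Big\{\int_\R|V|^{\gamma+1/2}\,dx:\ V\in L^{\gamma+1/2}(\R),\ Z\subset\E(V)\Big\},
$$
with $\inf\emptyset=\infty$. For $t\in2^\Z$ and $m\in\N=\{1,2,\ldots\}$ we count the points of $Z$ in a cell of size $t$,
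$$
n_{t,m}(Z):=\#\{E\in Z:\ t\leq\delta(E)<2t,\ mt\leq|E|<(m+1)t\} \,,
$$
and we set
$$
N_t(Z):=\sup_{m\in\N}\ \sqrt m\,\Big(n_{t,m}(Z)+\ln\Big(1+\sum_{m'\geq m}n_{t,m'}(Z)\Big)\Big).
$$
Our main result evaluates $I_\gamma$.

\begin{theorem}\label{main1}
Let $d=1$ and $\gamma>3/2$. There is a constant $C_\gamma$ such that for every sequence $Z$ in $\Omega$,
\begin{equation}\label{eq:main1}
C_\gamma^{-1}\sum_{t\in2^\Z}t^\gamma N_t(Z)\ \leq\ I_\gamma(Z)\ \leq\ C_\gamma\sum_{t\in2^\Z}t^\gamma N_t(Z) \,.
\end{equation}
In particular, $Z\subset\E(V)$ for some $V\in L^{\gamma+1/2}(\R)$ if and only if $\sum_tt^\gamma N_t(Z)<\infty$.
\end{theorem}

\emph{Remarks.} (1) If $Z\subset(-\infty,0)$, only $m=1$ contributes and $\sum_tt^\gamma N_t(Z)\asymp\sum_{E\in Z}|E|^\gamma$, so the lower bound contains the classical Lieb--Thirring inequality. If $Z$ is a single point, the sum is comparable to the left side of \eqref{eq:frank}.\\
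(2) Let $\Phi$ be any function of sequences that is monotone with respect to inclusion, for instance a positive power of a sum of non-negative weights. By the theorem, $\Phi(\E(V))\leq C\int|V|^{\gamma+1/2}\,dx$ holds for all $V$ if and only if $\Phi(Z)\leq C'\sum_tt^\gamma N_t(Z)$ holds for all $Z$. In this sense \eqref{eq:main1} contains \emph{every} inequality of Lieb--Thirring type for these potentials, up to the value of the constant.\\
(3) Eigenvalues at different distances from $[0,\infty)$ contribute additively to \eqref{eq:main1}, but eigenvalues at the same distance do not. For example, if $1\leq M\leq\lambda$, then $I_\gamma\asymp\sqrt\lambda\,M$ for an $M$-fold eigenvalue at $\lambda+i$, whereas $I_\gamma\asymp\sqrt\lambda\,\ln(1+M)$ for the $M$ points $\lambda+j+i$, $1\leq j\leq M$. This measures the violation of locality discussed in \cite{Cu,CuFr}.\\
(4) The closest earlier results on the inverse problem in $L^p$ are those of B\"ogli \cite{Bo1} and Cuenin \cite[Thm.~1]{Cu}. They use one bump of the potential for each eigenvalue and produce eigenvalues very near given points $E_j$. In \cite{Cu} this is done for $p>d$ with $\int|V|^p$ controlled by $\sum_j|E_j|^{d/2}\delta(E_j)^{p-d}\ln^d(|E_j|/\delta(E_j))$. In view of (3), the upper bound in \eqref{eq:main1} cannot be reached by treating the points one at a time. Inverse spectral theory was used to construct rapidly decaying complex potentials with infinitely many eigenvalues by Pavlov \cite{Pa}.\\
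(5) Our potentials have eigenvalues exactly at the points of $Z$, with at least the prescribed multiplicities. They may have further eigenvalues.

\medskip

The next two theorems concern arbitrary dimensions. Let
$$
M_t(Z):=\sup_{m\in\N}m^{1-d/2}\,n_{t,m}(Z) \,.
$$

\begin{theorem}\label{main2}
Let $d\geq1$ and $\gamma>\max\{1/2,\,2-d/2\}$. Then for all $V\in L^{\gamma+d/2}(\R^d)$,
\begin{equation}\label{eq:main2}
\sum_{t\in2^\Z}t^\gamma M_t(\E(V))\leq C_{\gamma,d}\int_{\R^d}|V|^{\gamma+d/2}\,dx \,.
\end{equation}
\end{theorem}

For $\gamma>d/2$ this is asymptotically the only restriction on bounded sequences of eigenvalues.

\begin{theorem}\label{main3}
Let $d\geq2$ and $\gamma>d/2$, and let $Z=(E_j)_{j\in\N}$ be a bounded sequence in $\Omega$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\sum_{t\in2^\Z}t^\gamma M_t(Z)<\infty$.
\item[(ii)] There are $V\in L^{\gamma+d/2}(\R^d)$ and $(E_j')_{j\in\N}\subset\E(V)$ with $|E_j'-E_j|/\delta(E_j)\to0$.
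\end{enumerate}
\end{theorem}

\emph{Remarks.} (1) In the common range of $\gamma$, \eqref{eq:main2} implies \eqref{eq:boegli}, because $\sum_mm^{-1}f((\ln\frac m2)_+)<\infty$. The gain in \eqref{eq:main2} is that a different energy $mt$ may be selected for each $t$.\\
(2) Suppose that $E_j\to E\in(0,\infty)$ non-tangentially, that is, $|E_j-E|\leq C\delta(E_j)$. Then for each $t$ only a bounded number of cells are occupied, and they have $m\asymp1/t$. Hence the sums in \eqref{eq:main1} and in (i) are finite if and only if
\begin{equation}\label{eq:nontang}
\sum_j\delta(E_j)^{\gamma+d/2-1}<\infty \,.
\end{equation}
This exponent is smaller by one than the exponent $\gamma+d/2$ for general sequences in \cite{Fr}.\\
(3) We do not know whether one can achieve $E_j'=E_j$ in (ii).

\medskip

Finally, we show that the restriction $\gamma>3/2$ in Theorem \ref{main1} is needed.

\begin{theorem}\label{main4}
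Let $d=1$.
\begin{enumerate}
\item[(a)] If $\gamma>1/2$ and if $Z$ is a bounded sequence in $\Omega$ with $\sum_{E\in Z}\delta(E)|E|^{\gamma-1}<\infty$, then $I_\gamma(Z)<\infty$.
\item[(b)] There is a $V\in L^2(\R)$ with eigenvalues $1+iy_j$, where $y_j\downarrow0$ and $\sum_jy_j=\infty$.
\end{enumerate}
Consequently, by \eqref{eq:nontang}, the lower bound in \eqref{eq:main1} fails for $1/2<\gamma\leq3/2$.
\end{theorem}

We leave open what should replace \eqref{eq:main1} in this range.

\medskip

The following picture lies behind the proofs. An imaginary potential of height $t$ on an interval of length $N/\sqrt t$ has $\int|V|^{\gamma+1/2}\,dx=t^\gamma N$, and it amplifies a wave of energy $mt$ by a factor $\exp(cN/\sqrt m)$. The same potential serves all energies at once, which accounts for the supremum in $N_t$. To create an eigenvalue the wave must also be reflected. By Plancherel's theorem, a potential that reflects many frequencies reflects each of them weakly, which accounts for the logarithm (Section \ref{sec:lower}).

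Conversely, the amplification makes the Jost function exponentially sensitive to perturbations, a phenomenon related to Davies's pseudomodes \cite{Da}. The main step of the paper, Proposition \ref{inverse}, turns this sensitivity into an exact statement: near the positive axis and up to a non-vanishing factor, the Jost function can be prescribed subject only to a growth condition.

\subsection*{Notation} We write $\|\cdot\|_s$ for the norms of both $L^s$ and the Schatten class $\mathfrak S^s$, and $\det_r$ for the regularized determinant of order $r$; see \cite{Si}. Constants $c,C>0$ may change from line to line, and $A\asymp B$ means $cB\leq A\leq CB$. We often use that replacing $V$ by $sV(\sqrt s\,\cdot)$ multiplies $\E(V)$ by $s$ and $\int|V|^p\,dx$ by $s^\gamma$, that $\E(\overline V)=\overline{\E(V)}$, and that
\begin{equation}\label{eq:deltak}
|k|\im k\leq\delta(k^2)\leq2|k|\im k\qquad\text{if}\ \im k>0 \,.
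\end{equation}


\section{Determinant bounds and the proof of Theorem \ref{main2}}\label{sec:det}

For $z\in\Omega$ let $K_V(z):=(-\Delta-z)^{-1/2}V(-\Delta-z)^{-1/2}$, with the principal branch of the root. By the inequalities of H\"older and Kato--Seiler--Simon \cite[Thm.~4.1]{Si}, for $s>\max\{1,d/2\}$,
\begin{equation}\label{eq:kss}
\|K_V(z)\|_s^s\leq\int_{\R^d}\frac{(2\pi)^{-d}\,d\xi}{|\xi^2-z|^s}\ \|V\|_s^s\leq C\,\delta(z)^{1-s}|z|^{d/2-1}\|V\|_s^s \,.
\end{equation}
We fix an integer $r>p$ and put
$$
D_V(z):={\det}_r(1+K_V(z)) \,.
$$
The non-zero eigenvalues of $K_V(z)$ agree, with multiplicities, with those of the Birman--Schwinger operator. Hence, by \cite[Lem.~3.2 and Prop.~4.1]{Fr}, $D_V$ is analytic in $\Omega$ and its sequence of zeroes is $\E(V)$. By \eqref{eq:kss} and \cite[Thm.~9.2]{Si}, $D_V$ depends continuously on $V\in L^p$, locally uniformly in $z$, and it is analytic on finite-dimensional affine families of potentials.

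In the rest of this section and in the next one we assume $p>\max\{2,(d+1)/2\}$, which is the hypothesis of Theorem \ref{main2}. We fix $q$ with $\max\{2,(d+1)/2\}<q<p$ and define
$$
\omega(t):=\int_{\R^d}\min\big\{(|V|/t)^q,(|V|/t)^r\big\}\,dx \,.
$$
Since $q<p<r$,
\begin{equation}\label{eq:omega}
\omega(st)\leq\max\{s^{-q},s^{-r}\}\,\omega(t)
\qquad\text{and}\qquad
\sum_{t\in2^\Z}t^p\omega(t)\leq C\int_{\R^d}|V|^p\,dx \,.
\end{equation}
Theorem \ref{main2} is therefore a consequence of the following bound for a single cell.

\begin{proposition}\label{cell}
For all $t$ and $m$ one has $n_{t,m}(\E(V))\leq C\,m^{d/2-1}\,t^{d/2}\omega(t)$.
\end{proposition}

The second step of the proof adapts a classical way of counting zeroes of functions of finite order in a disk; compare \cite{Li}.

\begin{proof}
\emph{Step 1.} Let
$$
f(z):=\det\big(1-(-K_V(z))^r\big)=\prod_{\tau^r=1}D_{\tau V}(z) \,.
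$$
To verify the second equality, write both sides as products over the eigenvalues of $K_V(z)$; the exponential factors cancel. Thus $\E(V)$ is contained in the sequence of zeroes of $f$. We claim that
\begin{equation}\label{eq:fbound}
\ln|f(z)|\leq C\,U(z) \,,\qquad U(z):=\delta(z)|z|^{d/2-1}\omega(\delta(z)) \,.
\end{equation}
Let $V'=V1_{\{|V|\geq\delta(z)\}}$ and $V''=V-V'$. Weyl's inequality bounds $\ln|f|$ by $\sum_j\ln(1+s_j(K_V)^r)$, where the $s_j$ are the singular values. We have $s_{2j}(K_V)\leq s_{2j-1}(K_V)\leq s_j(K_{V'})+s_j(K_{V''})$ and $\ln(1+(a+b)^r)\leq C(a^q+b^r)$. Hence $\ln|f|\leq C(\|K_{V'}\|_q^q+\|K_{V''}\|_r^r)$, and \eqref{eq:fbound} follows from \eqref{eq:kss}.

\emph{Step 2.} Let $z_0=k_0^2$ with $y_0:=\im k_0>0$. We show that $f$ has at most $CU(z_0)$ zeroes in $\{|z-z_0|\leq c\,\delta(z_0)\}$. This proves the proposition, since each cell is covered by a bounded number of such disks with centers in the cell.

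Choose $\alpha$ with $1<\alpha<\sigma:=\min\{q-1,2q-d\}$. For $\re\zeta\geq0$ let
$$
k(\zeta):=k_0-\tfrac i2y_0+iy_0\zeta^{1/\alpha} \,,\qquad h(\zeta):=f(k(\zeta)^2) \,,
$$
and abbreviate $a=1+|\zeta|^{1/\alpha}$ and $b=|k(\zeta)|/|k_0|$. Since $\alpha>1$, we have $\im k(\zeta)\asymp ay_0$. Together with $|k(\zeta)-k_0|\leq ay_0$ this gives $c\leq b\leq Ca$. By \eqref{eq:deltak}, $\delta(k(\zeta)^2)\asymp ab\,\delta(z_0)$, so \eqref{eq:omega} and \eqref{eq:fbound} yield
$$
\ln|h(\zeta)|\leq C\,U(z_0)\,a^{1-q}b^{d-1-q}\leq C\,U(z_0)\,a^{-\sigma} \,.
$$
In particular, $h$ is bounded and continuous in the closed right half-plane. Its zeroes $\zeta_j$ satisfy the Poisson--Jensen inequality
$$
\sum_j\ln\Big|\frac{T+\overline{\zeta_j}}{T-\zeta_j}\Big|\leq-\ln|h(T)|+\frac1\pi\int_\R\frac{T\,\ln_+|h(is)|}{T^2+s^2}\,ds \,,\qquad T>0 \,.
$$
By \eqref{eq:kss} with $s=p$, we have $h(T)-1=O(T^{-(2p-d)/\alpha})=o(1/T)$ as $T\to\infty$. We multiply by $T$, let $T\to\infty$ and obtain, by Fatou's lemma and $\sigma>\alpha$,
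$$
2\sum_j\re\zeta_j\leq\frac1\pi\int_\R\ln_+|h(is)|\,ds\leq C\,U(z_0) \,.
$$
If $c$ is small, each $k$ with $|k-k_0|\leq cy_0$ equals $k(\zeta)$ for some $\zeta$ with $\re\zeta\geq2^{-\alpha-1}$. In view of \eqref{eq:deltak}, this proves the assertion.
\end{proof}


\section{Backscattering and the lower bound in Theorem \ref{main1}}\label{sec:lower}

Let $d=1$ and $p>2$. To obtain the logarithmic term in $N_t$ we bound the number of occupied cells.

\begin{lemma}\label{occupied}
Let $\ell\geq1$ and $G:=\omega(1)/\ell$. The set $\mathcal M$ of integers $m\in[\ell^2,4\ell^2)$ with $n_{1,m}(\E(V))\neq0$ has at most $e^{C(1+G)}$ elements.
\end{lemma}

\begin{proof}
For each $m\in\mathcal M$ choose an eigenvalue $k_m^2$, $\im k_m>0$, in the corresponding cell. Then $|k_m|\asymp\ell$ and $1/2\leq|k_m|\im k_m\leq2$. Define
$$
(\Phi_mW)(x):=\int_{-\infty}^xe^{2ik_m(x-s)}W(s)\,ds \,.
$$

\emph{Step 1.} We claim that
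\begin{equation}\label{eq:reflection}
\|\Phi_mV\|_\infty\geq\ell\,e^{-C(1+G)} \,.
\end{equation}
Write $k=k_m$ and $y=\im k$. From $|V|\leq\frac12+C\min\{|V|^q,|V|^r\}$ we get, for every interval $J$ and every $x$,
\begin{equation}\label{eq:intV}
\frac1{2|k|}\int_J|V|\,ds\leq\frac y2|J|+CG \,,\qquad
\frac1{|k|}\int_\R e^{-y|x-s|/2}|V(s)|\,ds\leq C(1+G) \,.
\end{equation}
Consider the bounded operators on $L^\infty(\R)$ given by
$$
(T_\pm u)(x):=\frac i{2k}\int_{\pm(x-s)>0}e^{ik|x-s|}V(s)u(s)\,ds \,.
$$
If $(1+T_+)u=f$, then $v=T_+u$ is a bounded solution of $v'=(ik-\frac i{2k}V)v+\frac i{2k}Vf$. Hence
$$
v(x)=\frac i{2k}\int_{-\infty}^x\exp\Big(ik(x-s)-\frac i{2k}\int_s^xV\Big)V(s)f(s)\,ds \,,
$$
and \eqref{eq:intV} shows that $\|u\|_\infty\leq e^{C(1+G)}\|(1+T_+)u\|_\infty$. By reflection the same holds for $T_-$.

An eigenfunction $u$ is bounded and satisfies $(1+T_++T_-)u=0$, that is,
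$$
(1+T_+)(1+T_-)u=T_+T_-u \,.
$$
Therefore $\|T_+T_-\|\geq e^{-C(1+G)}$. On the other hand, $T_+T_-$ has the integral kernel
$$
-\frac1{4k^2}\,e^{ik|x-s|}\,(\Phi_mV)(\min\{x,s\})\,V(s) \,,
$$
so $\|T_+T_-\|\leq C(1+G)\|\Phi_mV\|_\infty/\ell$ by \eqref{eq:intV}. This proves \eqref{eq:reflection}.

\emph{Step 2.} An interval of length $1/\ell$ contains a bounded number of the $|k_m|$, and $\im k_m\asymp1/\ell$. Hence $\sum_m|2k_m-\xi|^{-2}\leq C\ell^2$ for all $\xi\in\R$. By Plancherel's theorem, $W\mapsto(\Phi_mW)_m$ has norm at most $C\ell$ from $L^2(\R)$ to $L^2(\mathcal M\times\R)$. The same bound holds trivially for the $L^\infty$-norms, and by interpolation
\begin{equation}\label{eq:square}
\sum_{m\in\mathcal M}\|\Phi_mW\|_s^s\leq C\ell^s\|W\|_s^s \,,\qquad2\leq s<\infty \,.
\end{equation}
Moreover, $(\Phi_mW)'=2ik_m\Phi_mW+W$ implies $(|\Phi_mW|^s)'\leq s|\Phi_mW|^{s-1}|W|$, and so
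\begin{equation}\label{eq:gn}
\|\Phi_mW\|_\infty^s\leq s\,\|\Phi_mW\|_s^{s-1}\|W\|_s \,.
\end{equation}
Let $(W,s)$ be either $(V1_{\{|V|\geq1\}},q)$ or $(V1_{\{|V|<1\}},r)$. In both cases $\|W\|_s^s\leq G\ell$. For each $m$, \eqref{eq:reflection} holds with one of these two functions $W$ in place of $V$, after increasing $C$. Then \eqref{eq:gn} gives $\|\Phi_mW\|_s^s\geq\ell^{s+1}e^{-C(1+G)}$. Since the right side of \eqref{eq:square} is at most $CG\ell^{s+1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{main1}]
By \eqref{eq:omega} it suffices to prove $N_t(\E(V))\leq C\sqrt t\,\omega(t)$, and by scaling we may take $t=1$. Let $m\in\N$ and $G=\omega(1)/\sqrt m$. Proposition \ref{cell} gives $n_{1,m}\leq CG$. Combining that proposition with Lemma \ref{occupied} for $\ell=2^j\sqrt m$, we find
$$
\sum_{m'\geq m}n_{1,m'}\leq\sum_{j\geq0}C\,2^{-j}G\,e^{C(1+2^{-j}G)}\leq CG\,e^{C(1+G)} \,.
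$$
Thus $\ln(1+\sum_{m'\geq m}n_{1,m'})\leq CG$, both for $G\leq1$ and for $G\geq1$.
\end{proof}


\section{An inverse theorem for the Jost function}\label{sec:inverse}

In this section $d=1$, and $k=\sqrt z$ denotes the root with \emph{positive real part}, which is analytic across the positive axis. Let $\Sigma:=\{x\in\C:|\im x|\leq\re x\}$. We call a function $g$ \emph{admissible} if it is analytic in a neighborhood of $\Sigma$, if on $[0,\infty)$ it is positive and decreases from $g(0)=80$ to zero, and if
$$
|g(x)|+|g'(x)|\leq10\,g(|x|)\qquad\text{for all}\ x\in\Sigma \,.
$$
(The numerical values in this section have no significance.) Our potentials will be perturbations of $ig$. The constants in Lemma \ref{background} and Proposition \ref{inverse} are absolute.

\begin{lemma}\label{background}
There is a $\lambda_0$ such that for each admissible $g$ the equation $\mu'+\mu^2=ig-z$ has solutions $\mu_\pm(x,z)$, $x\geq0$, which are jointly continuous, analytic in $z\in\Pi_0:=\{\re z>\lambda_0,\ |\im z|<22\}$, and satisfy
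\begin{equation}\label{eq:mu}
\Big|\mu_\pm(x,z)\mp\Big(ik+\frac{g(x)}{2k}\Big)\Big|\leq\frac{6\,g(x)}{|z|} \,.
\end{equation}
\end{lemma}

\begin{proof}
With $\mu=\pm(ik+\frac g{2k})+\nu$ the equation becomes $\nu'\pm2ik\nu=-B[\nu]$, where $B[\nu]=\pm\frac{g'}{2k}+(\nu\pm\frac g{2k})^2$. It is satisfied if
$$
\nu(x)=\int_0^{\infty e^{\pm i\pi/4}}e^{\pm2iks}\,B[\nu](x+s)\,ds \,,\qquad x\in\Sigma \,.
$$
Consider the continuous functions $\nu$ on $\Sigma\times\Pi_0$ which are analytic in the interior and satisfy $|\nu|\leq6g(|x|)/|z|$. For large $\lambda_0$ they obey $|B[\nu]|\leq6g(|x|)/|k|$. On the ray of integration we have $x+s\in\Sigma$, $|x+s|\geq|x|$ and $|e^{\pm2iks}|\leq e^{-|k||s|}$. Hence the right side maps this set of functions into itself, with Lipschitz constant $O(1/\lambda_0)$ in the supremum norm. It therefore has a fixed point.
\end{proof}

The functions
$$
\psi(x,z):=\exp\int_0^x\mu_+(s,z)\,ds \,,\qquad\phi(x,z):=\exp\int_0^x\mu_-(s,z)\,ds
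$$
solve $-u''+igu=zu$. For $\im z>0$ the function $\psi$ decays exponentially, locally uniformly in $z$. The point of the construction is that $\phi$ also decays, as long as $g$ is large compared with $\im z$. Indeed, \eqref{eq:mu} and $\im k=\im z/(2\re k)$ give, after increasing $\lambda_0$,
\begin{equation}\label{eq:phi}
|\phi(x,z)|^2\leq\exp\Big(-\frac1{3\sqrt{|z|}}\int_0^xg\,ds\Big)\qquad\text{if}\ z\in\Pi_0,\ \im z\leq\tfrac12g(x) \,.
\end{equation}

Given $\lambda_0+22\leq a<b$, let
$$
X:=[a,b]+i[-2,0] \,,\qquad\Pi:=(a-21,b+21)+i(-21,21) \,.
$$
For $0<y\leq20$ let $\Gamma_y$ be the positively oriented boundary of $[a-20,b+20]+i[-20,y]$. Finally, let $y(x):=\min\{20,g(x)/2\}$.

\begin{proposition}\label{inverse}
There is a $c_0>0$ with the following property. Let $g$ be admissible and let $F$ be analytic in $\C\setminus X$ with $F(\infty)=1$. Assume that
\begin{equation}\label{eq:growth}
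\beta(x):=\int_{\Gamma_{y(x)}}|F(\zeta)-1|\exp\Big(-\frac1{3\sqrt{|\zeta|}}\int_0^xg\,ds\Big)|d\zeta|\leq c_0\,g(x)\qquad\text{for all}\ x\geq0 \,.
\end{equation}
Then there is an even potential $V$ with $|V(x)|\leq2g(|x|)$ such that $\E(V)$ contains the zeroes of $F$ in $\Pi\cap\{\im z>0\}$, counted according to their orders.
\end{proposition}

The algebra in Step 2 below is that of the dressing method \cite{ZaSh} and of the method of spectral mappings \cite{Yu}. What makes it effective here is that the contour can be moved with $x$, so that \eqref{eq:phi} compensates for the growth of $F$.

\begin{proof}
By \eqref{eq:mu} and Cauchy's estimate,
\begin{equation}\label{eq:lip}
|\mu_\pm(x,z)-\mu_\pm(x,\zeta)|\leq C|z-\zeta|\qquad\text{for}\ z,\zeta\in\Pi \,.
\end{equation}
Moreover, $w(\zeta):=\mu_+(0,\zeta)-\mu_-(0,\zeta)$ satisfies $|w(\zeta)|\geq|\zeta|^{1/2}$. We write $\oint$ for an integral over $\Gamma_y$ whose value, by Cauchy's theorem, does not depend on $y$. Note that $\beta\leq80c_0$ is small.

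\emph{Step 1. Choice of a density.} For bounded analytic functions $h$ on $\Pi$ put
$$
(Sh)(z):=\frac1{2\pi i}\oint\frac{F(\zeta)-1}{z-\zeta}\Big(\frac{\mu_+(0,z)-\mu_-(0,\zeta)}{w(\zeta)}\,h(\zeta)-h(z)\Big)d\zeta \,.
$$
The expression in parentheses vanishes at $z=\zeta$. By \eqref{eq:lip} and $\dist(\Gamma_{20},\partial\Pi)=1$, it is bounded by $C|z-\zeta|\,\|h\|_\infty$ for $\zeta\in\Gamma_{20}$. Hence $\|S\|\leq C\beta(0)$, and for small $c_0$ there is a solution of $h=1+Sh$ with $|h-1|\leq1/2$. Let $\sigma:=(F-1)h/(2\pi iw)$. If $z\in\Pi$ lies outside of $\Gamma_y$, then $\frac1{2\pi i}\int_{\Gamma_y}\frac{F(\zeta)-1}{z-\zeta}\,d\zeta=F(z)-1$, and therefore
\begin{equation}\label{eq:jost}
1+\int_{\Gamma_y}\frac{\mu_+(0,z)-\mu_-(0,\zeta)}{z-\zeta}\,\sigma(\zeta)\,d\zeta=1+Sh(z)+(F(z)-1)h(z)=F(z)h(z) \,.
\end{equation}
Next, the analytic function
$$
\xi_0(z):=1-\oint\frac{\mu_-(0,\zeta)-\mu_-(0,z)}{z-\zeta}\,\sigma(\zeta)\,d\zeta
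$$
satisfies $|\xi_0-1|\leq1/2$ on $\Pi$. Our density is $\rho:=\sigma/\xi_0$. It is analytic in $\Pi\setminus X$, and $|\rho(\zeta)|\leq|F(\zeta)-1|\,|\zeta|^{-1/2}$. By \eqref{eq:phi},
\begin{equation}\label{eq:key}
\int_{\Gamma_{y(x)}}|\zeta|^{1/2}\,|\phi(x,\zeta)|^2\,|\rho(\zeta)|\,|d\zeta|\leq\beta(x) \,.
\end{equation}

\emph{Step 2. The potential.} On the Banach space of analytic functions on $\Pi$ with finite norm $\|\xi\|:=\sup|z|^{-1/2}|\xi(z)|$ consider
$$
(T_x\xi)(z):=\oint\frac{\mu_-(x,\zeta)-\mu_-(x,z)}{z-\zeta}\,\phi(x,\zeta)^2\,\xi(\zeta)\,\rho(\zeta)\,d\zeta \,.
$$
Using a fixed contour we see that $T_x$ is a smooth function of $x$. Using $\Gamma_{y(x)}$, \eqref{eq:lip} and \eqref{eq:key} we see that $\sup|T_x\xi|\leq C\beta(x)\|\xi\|$. Hence, for small $c_0$, we have $\|T_x\|\leq1/2$, and $\xi(x,\cdot):=(1+T_x)^{-1}1$ is smooth in $x$ with $|\xi|\leq2$. By the definition of $\rho$, $\xi(0,\cdot)=\xi_0$. We put
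$$
\chi:=\phi\,\xi \,,\qquad A(x):=\oint\phi(x,\zeta)\chi(x,\zeta)\rho(\zeta)\,d\zeta \,,\qquad V:=ig-2A' \,.
$$

If $u$ solves $-u''+igu=zu$ and $z\notin\Gamma_y$, we define
$$
L_u(x,\zeta):=\frac{u(x)\phi'(x,\zeta)-u'(x)\phi(x,\zeta)}{z-\zeta} \,,\qquad
\tilde u:=u-\int_{\Gamma_y}L_u\,\chi\,\rho\,d\zeta \,.
$$
Here primes are derivatives in $x$, and under an integral sign $\phi$ and $\chi$ are evaluated at $(x,\zeta)$. For $u=\phi(\cdot,z)$ the singularity at $\zeta=z$ is removable, and the equation $\xi+T_x\xi=1$ says that $\tilde u=\chi(\cdot,z)$. In general $L_u'=u\phi$, and so
\begin{equation}\label{eq:first}
\tilde u'=u'-Au-\int_{\Gamma_y}L_u\,\chi'\rho\,d\zeta \,.
\end{equation}
Let $e(x,\zeta):=\chi''-(V-\zeta)\chi$. Differentiating once more, we find
\begin{align*}
\tilde u''-(V-z)\tilde u
&=2A'u-(Au)'-u\oint\phi\chi'\rho\,d\zeta-\int_{\Gamma_y}L_u\,\big(e+(z-\zeta)\chi\big)\rho\,d\zeta\\
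&=-\int_{\Gamma_y}L_u\,e\,\rho\,d\zeta \,,
\end{align*}
where we used $\oint(z-\zeta)L_u\chi\rho\,d\zeta=u\oint\phi'\chi\rho\,d\zeta-Au'$. For $u=\phi(\cdot,z)$ this reads $(1+T_x)(e/\phi)=0$, so $e=0$. We conclude that for \emph{every} $u$,
\begin{equation}\label{eq:dressed}
-\tilde u''+V\tilde u=z\tilde u \,.
\end{equation}

Let us estimate $V$. By \eqref{eq:key}, $|A|\leq2\beta$. Equation \eqref{eq:first} with $u=\phi(\cdot,z)$ says that $(1+T_x)(\chi'/\phi)=\mu_--A$, whence $\|\chi'/\phi\|\leq C$. We differentiate $A$ on a fixed contour, move the contour to $\Gamma_{y(x)}$ and use \eqref{eq:key} to get
$$
|A'(x)|=\Big|\oint\phi^2\,\big(\mu_-\xi+\chi'/\phi\big)\,\rho\,d\zeta\Big|\leq C\beta(x)\leq Cc_0\,g(x) \,.
$$
Thus $|V|\leq2g$ if $c_0$ is small.

\emph{Step 3. The eigenvalues.} Let $z\in\Pi$ with $\im z>0$. We apply Step 2 to $u=\psi(\cdot,z)$ with any $y<\im z$, $y\leq20$. The resulting solution of \eqref{eq:dressed},
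$$
\tilde\psi(x,z)=\psi(x,z)\Big(1+\int_{\Gamma_y}\frac{\mu_+(x,z)-\mu_-(x,\zeta)}{z-\zeta}\,\phi^2\,\xi\,\rho\,d\zeta\Big),
$$
is independent of $y$ and analytic in $z$. For large $x$ we may take $y=y(x)$, and \eqref{eq:key} shows that the last factor tends to $1$, locally uniformly in $z$. Hence $\tilde\psi(\cdot,z)$ is non-trivial and decays exponentially, and by Cauchy's formula its $z$-derivatives decay exponentially as well. By \eqref{eq:jost},
$$
\tilde\psi(0,z)=F(z)h(z) \,.
$$
We extend $V$ to an even function. If $F$ vanishes to order $n$ at $E$, then the functions $u_j=\partial_z^j\tilde\psi(\cdot,E)/j!$, $0\leq j<n$, vanish at $x=0$. Their odd extensions belong to $H^2(\R)$ and form a Jordan chain of $-d^2/dx^2+V$ at $E$.
\end{proof}

We now construct a suitable $F$ for a finite sequence. The following result is valid for all $\gamma>1/2$. Let $\lambda_1:=\lambda_0+1000$.

\begin{proposition}\label{block}
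Let $\gamma>1/2$ and let $Z$ be a finite, non-empty sequence in $\{\re z\geq\lambda_1,\ 0<\im z<2\}$. Let $Z_m$ be its part in $\{m\leq|z|<m+1\}$, and put
$$
\mathcal M:=\{m\in\N:Z_m\neq\emptyset\} \,,\qquad b_m:=\sum_{E\in Z_m}\im E \,,\qquad i_m:=\#\{m'\in\mathcal M:m'\geq m\} \,.
$$
Then $I_\gamma(Z)\leq C_\gamma N$, where $N:=\max_{m\in\mathcal M}\sqrt m\,(b_m+\ln(1+i_m))$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $L\geq8$ be a large absolute constant and $G_m:=LN/\sqrt m$ for $m\in\mathcal M$. Then $G_m\geq\max\{8b_m,5\}$ and
$$
\sum_{m\in\mathcal M}e^{-G_m/2}\leq\sum_{i\geq1}(1+i)^{-L/2}=:\eta \,,
$$
where $\eta\to0$ as $L\to\infty$. Let $\zeta_m:=m-i$ and $B_m(z):=\prod_{E\in Z_m}(z-E)/(z-\overline E)$. The zeroes and poles of $B_m$ lie within distance $4$ of $\zeta_m$, so $|B_m(z)|^{\pm1}\leq e^{2b_m}$ for $|z-\zeta_m|\geq5$. Hence
$$
\frac1{B_m(z)}=\sum_{j\geq0}a_j(z-\zeta_m)^{-j}\qquad\text{with}\ a_0=1,\ |a_j|\leq e^{2b_m}5^j \,.
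$$
We define $f_m(z):=B_m(z)\sum_{0\leq j<G_m}a_j(z-\zeta_m)^{-j}$. This function vanishes on $Z_m$. Summing geometric series, and using $|B_m|\leq1$ in the upper half-plane, we obtain
\begin{equation}\label{eq:fm}
|f_m(z)-1|\leq\frac{C\,e^{-G_m/2}}{|z-\zeta_m|^2}\quad\text{if}\ |z-\zeta_m|\geq15 \,,\qquad
|f_m(z)|\leq e^{3G_m}\quad\text{if}\ \im z\geq0 \,.
\end{equation}

\emph{Step 2.} We apply Proposition \ref{inverse} with $a=\min\mathcal M-1$, $b=\max\mathcal M+1$ and
$$
F:=\prod_{m\in\mathcal M}f_m \,,\qquad g(x):=\frac{80}{1+x/R} \,,\qquad R:=20LN \,.
$$
The function $g$ is admissible and the poles of $F$ lie in $X$. By \eqref{eq:fm}, for large $L$ the integral of $|F-1|$ over the part of $\Gamma_y$ outside the disks $\Delta_m:=\{|z-\zeta_m|<15\}$ is at most $C\eta$, uniformly in $y$. If $x\leq R$, then $y(x)=20$ and the contour misses these disks, so $\beta(x)\leq C\eta\,g(x)$.

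Now let $s:=1+x/R\geq2$. The exponential factor in \eqref{eq:growth} equals $s^{-80R/(3\sqrt{|\zeta|})}$. It is at most $s^{-500G_m}$ whenever $|\zeta|\leq1.1\,m$. This applies on $\Delta_m$ and, with $m=\max\mathcal M$, on the whole contour; in particular the factor is everywhere at most $1/s$. Only the upper side of the contour meets $\Delta_m$. A point of $\Delta_m$ lies in at most $30$ disks $\Delta_{m'}$, and for these $G_{m'}\leq\frac43G_m$. So \eqref{eq:fm} gives $|F-1|\leq Ce^{120G_m}$ on $\Gamma_y\cap\Delta_m$. Altogether,
$$
\beta(x)\leq\frac{C\eta}s+C\sum_{m\in\mathcal M}e^{120G_m}s^{-500G_m}\leq\frac{C\eta}s\leq C\eta\,g(x) \,.
$$
Thus \eqref{eq:growth} holds if $L$ is large. We obtain a potential with $Z\subset\E(V)$ and $\int_\R|V|^p\,dx\leq C\int_0^\infty g^p\,dx\leq C_\gamma N$, since $p>1$.
\end{proof}


\section{Superposition of potentials and the proofs of Theorems \ref{main1} and \ref{main4}}\label{sec:super}

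Potentials that are placed far apart keep their eigenvalues approximately. This idea is used in \cite{Bo1,Cu,GoSt}, and we need it in the following form, proved in Appendix \ref{sec:app}.

\begin{lemma}\label{far}
Let $V_1,V_2\in L^p(\R^d)$. Then $D_{V_1+V_2(\cdot-a)}\to D_{V_1}D_{V_2}$ as $|a|\to\infty$. The convergence is locally uniform in $z\in\Omega$ and in $V_1,V_2$ from finite-dimensional affine families.
\end{lemma}

In one dimension the resulting errors can be removed, because finitely many eigenvalues can be moved independently, even if they are degenerate.

\begin{lemma}\label{move}
Let $V\in L^p(\R)$ and let $\mathcal U$ be a finite union of open disks with disjoint closures in $\Omega$. Assume that $\E(V)$ has $n$ points in $\mathcal U$ and none on $\partial\mathcal U$. For small $W$ let $P_W$ be the monic polynomial whose zeroes are the points of $\E(V+W)$ in $\mathcal U$. Then there is an $n$-dimensional subspace of $C_c^\infty(\R)$ on which $W\mapsto P_W$ is, near $W=0$, a biholomorphic map onto an open set of monic polynomials of degree $n$.
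\end{lemma}

\begin{proof}
Let $H=-d^2/dx^2+V$ and let $Q_W$ be the Riesz projection of $H+W$ for $\mathcal U$. The power sums $\tr((H+W)^jQ_W)$, $1\leq j\leq n$, are holomorphic coordinates for $P_W$. By first order perturbation theory, their derivatives at $0$ in the direction $W$ are $j\tr(WH^{j-1}Q_0)$. For a polynomial $f$ let $\Theta_f$ be the integral kernel of $f(H)Q_0$, and let $\rho_f(x):=\Theta_f(x,x)$. By the inverse function theorem it suffices to show that $\rho_f\not\equiv0$ if $f\neq0$ and $\deg f<n$.

Since $H^*=\overline H$, the kernel $\Theta_f$ is symmetric. It is therefore a linear combination of products $u(x)v(y)$ with $u,v\in\ran Q_0$, and $\partial_1^2\Theta_f=V(x)\Theta_f-\Theta_{zf}$. With $\tau(x):=(\partial_1\partial_2\Theta_f)(x,x)$ we get, almost everywhere,
$$
\rho_f''=2\tau+2V\rho_f-2\rho_{zf} \,,\qquad\tau'=V\rho_f'-\rho_{zf}' \,.
$$
Suppose that $\rho_f\equiv0$. Then $\rho_{zf}'=0$ and, being integrable, $\rho_{zf}\equiv0$. By induction, $\rho_{\tilde f}\equiv0$ for every polynomial multiple $\tilde f$ of $f$.

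The eigenvalues of $H$ are geometrically simple, since the Wronskian of two eigenfunctions is constant and integrable. So the minimal polynomial of $H$ on $\ran Q_0$ has degree $n$, and $f(H)Q_0\neq0$. Hence there is a multiple $\tilde f$ of $f$ for which the range of $\tilde f(H)Q_0$ is spanned by one eigenfunction $u$. Then $\rho_{\tilde f}=cu^2$ with $c\neq0$, a contradiction.
\end{proof}

\begin{proposition}\label{super}
Let $V_i\in L^p(\R^d)$ with $\sum_i\|V_i\|_p^p<\infty$, let $Z_i\subset\E(V_i)$ be finite and let $\epsilon,\epsilon_i>0$. Then there is a $V$ with
$$
\|V\|_p\leq\Big(\sum_i\|V_i\|_p^p\Big)^{1/p}+\epsilon\qquad\text{and}\qquad Z_1'+Z_2'+\ldots\subset\E(V) \,,
$$
where $Z_i'$ is obtained by moving each point of $Z_i$ by at most $\epsilon_i$. If $d=1$, one can take $Z_i'=Z_i$. Thus, for finite sequences $Z_i$,
\begin{equation}\label{eq:subadd}
I_\gamma(Z_1+Z_2+\ldots)\leq\sum_iI_\gamma(Z_i) \,.
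\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} Let $d=1$ and $\epsilon'>0$. We show that for all large $a$ there is a $W$ with $\|W\|_p\leq\epsilon'$ and $Z_1+Z_2\subset\E(V_1+V_2(\cdot-a)+W)$. Let $\mathcal U$ be a union of small disks around the points of $Z_1+Z_2$. Lemma \ref{move} applied to $V_i$ gives a polynomial $P_i^0$ and, for each monic $P_i$ of the same degree near $P_i^0$, a small perturbation $W_i(P_i)$ which produces it. Let $\Psi_a(P_1,P_2)$ be the monic polynomial whose zeroes are the eigenvalues in $\mathcal U$ for the potential
$$
V_1+W_1(P_1)+(V_2+W_2(P_2))(\cdot-a) \,.
$$
By Lemma \ref{far}, $\Psi_a(P_1,P_2)\to P_1P_2$ as $a\to\infty$, uniformly near $(P_1^0,P_2^0)$. The map $(P_1,P_2)\mapsto P_1P_2$ is holomorphic between spaces of the same dimension and has finite fibers. So its local degree at $(P_1^0,P_2^0)$ is positive. By the stability of the degree, for large $a$ the equation $\Psi_a(P_1,P_2)=P_1^0P_2^0$ has a solution in any given neighborhood of $(P_1^0,P_2^0)$. This is the assertion.

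\emph{Step 2.} We may assume that $\epsilon_i<\frac12\min_{E\in Z_i}\delta(E)$. Let $V_i'$ be the restriction of $V_i$ to a ball so large that $\|V_i-V_i'\|_p\leq2^{-i-1}\epsilon$. Put $U_1=V_1$ and $U_i=U_{i-1}+V_i(\cdot-a_i)+W_i$, where $a_1=0$ and the $a_i$ are so large that the $V_i'(\cdot-a_i)$ have disjoint supports.

If $d=1$, Step 1 allows us to achieve $Z_1+\ldots+Z_i\subset\E(U_i)$ with $\|W_i\|_p\leq2^{-i-1}\epsilon$. If $d\geq2$, we take $W_i=0$. By Lemma \ref{far} and Hurwitz's theorem, for large $a_i$ the sequence $\E(U_i)$ contains $Z_i$ and the eigenvalues selected before, up to displacements of at most $2^{-i}\min_{j\leq i}\epsilon_j$. In both cases $U_i$ converges in $L^p$ to a $V$ which obeys the stated bound. Since $D_{U_i}\to D_V$ locally uniformly, Hurwitz's theorem completes the proof.
\end{proof}

Individual points are easily dealt with. Let $E=k^2$ with $\im k>0$ and let $\langle x\rangle=(1+|x|^2)^{1/2}$. Then $e^{ik\langle x\rangle}$ is an eigenfunction with eigenvalue $E$ for the potential
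\begin{equation}\label{eq:single}
V_E(x)=E\langle x\rangle^{-2}+ik\big((d-1)\langle x\rangle^{-1}+\langle x\rangle^{-3}\big) \,.
\end{equation}
If $p>d$, then $\|V_E\|_p$ is bounded for $E$ in bounded sets.

\begin{proof}[Proof of the upper bound in Theorem \ref{main1}]
We may assume that the sum in \eqref{eq:main1} is finite. Then the part $Z^t$ of $Z$ in $\{t\leq\delta<2t\}$ is finite for each $t$. By \eqref{eq:subadd} it suffices to prove $I_\gamma(Z^t)\leq Ct^\gamma N_t(Z)$, and by scaling we may take $t=1$. There are at most $CN_1(Z)$ points in $Z^1$ with $|E|<\lambda_1+2$, and for each of them we use \eqref{eq:single}. The remaining points satisfy $\re E\geq\lambda_1$. We apply Proposition \ref{block} to those in the upper half-plane and to the complex conjugates of the others. In both cases $b_m\leq2n_{1,m}(Z)$ and $i_m\leq\sum_{m'\geq m}n_{1,m'}(Z)$, so $N\leq2N_1(Z)$. Another application of \eqref{eq:subadd} finishes the proof.
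\end{proof}

\begin{proof}[Proof of Theorem \ref{main4}]
(a) First let $Z\subset\{1\leq|z|<2\}$, $B:=\sum_{E\in Z}\delta(E)$ and $t_j:=2^{-j-1}/\lambda_1$. At most $B/t_0$ points have $\delta(E)\geq t_0$, and for these we use \eqref{eq:single}. The others can be divided into finite sequences $Z_0,Z_1,\ldots$ with $\sum_{E\in Z_j}\delta(E)\leq t_j$ for $j\geq1$. Proposition \ref{block}, applied to the two halves of $t_j^{-1}Z_j$, gives $I_\gamma(Z_0)\leq C(1+B)$ and $I_\gamma(Z_j)\leq Ct_j^{\gamma-1/2}\ln(1/t_j)$ for $j\geq1$. So $Z$ splits into finite pieces whose values of $I_\gamma$ add up to at most $C(1+B)$. By scaling, the part of a general $Z$ in $\{s\leq|z|<2s\}$ contributes at most $C(s^\gamma+s^{\gamma-1}\sum\delta(E))$, the sum being over that part. We add these bounds over $s\in2^\Z$, $s\leq\sup_{E\in Z}|E|$, and use \eqref{eq:subadd}.

(b) The example is modelled on the critical growth rate for the Blaschke condition found in \cite{HaKo}. Let $\lambda=\lambda_1$, $[a,b]=[\lambda-1,\lambda+1]$, $w=i/(z-\lambda)$ and
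$$
F_0:=e^{-w}\cos\frac w{\ln(2+w)} \,.
$$
This is an analytic function of $z\in\C\setminus X$, which equals $1$ at infinity and has no zeroes for $|w|\leq1/5$. Let $F:=F_0P$, where $P$ is a Taylor polynomial of $1/F_0$ in the variable $w$ of such high degree that $\int_{\Gamma_{20}}|F-1|\,|d\zeta|\leq c_0$. On the upper side of $\Gamma_y$ we have $\re w=y|w|^2$ and $|w|\leq1/y$, and therefore $\ln|F_0|\leq-y|w|^2+C|w|/\ln(2+|w|)$. Treating $|w|\leq y^{-1/2}$ and $|w|>y^{-1/2}$ separately, we find
$$
\ln|F-1|\leq\frac C{y\ln^2(2+1/y)}\qquad\text{on}\ \Gamma_y \,.
$$
For $R\geq1$ let $g(x):=80(1+s)^{-1/2}\Lambda^{-3/4}$ with $s=x/R$ and $\Lambda=\ln(e+s)$. This function is admissible and square integrable. Where $g\geq40$, \eqref{eq:growth} holds by the choice of $P$. Elsewhere $s\geq c$, and we have $\ln|F-1|\leq Cs^{1/2}\Lambda^{-5/4}$ on $\Gamma_{y(x)}$, while $\int_0^xg\geq xg(x)\geq cRs^{1/2}\Lambda^{-3/4}$. So \eqref{eq:growth} holds if $R$ is large. The zeroes $w_j>0$ of $F_0$ satisfy $w_j\sim\pi j\ln j$. Proposition \ref{inverse} yields a $V\in L^2(\R)$ with eigenvalues $\lambda+i/w_j$, and it remains to rescale.
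\end{proof}


\section{Proof of Theorem \ref{main3}}

We use imaginary multiples of the characteristic function of a ball. Their eigenvalues were studied in \cite{BoPeSt,BoPe}. We need a local lower bound of Weyl's order.

\begin{lemma}\label{ball}
Let $d\geq2$, $\Lambda>0$, $\theta>1$ and $0<\eta<1$. There are $c,t_0>0$ such that the following holds for $0<t\leq t_0$, $R=t^{-\theta}$, $t\leq s\leq2t$ and $90t\leq\lambda\leq\Lambda$. The disk $\{|z-\lambda-is|\leq\eta t/4\}$ contains at least $c\,t\lambda^{d/2-1}R^d$ points of $\E(is1_{\{|x|<R\}})$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $w_0:=\sqrt\lambda R/2$, which is large for small $t$, and let $\nu=l+d/2-1\leq w_0/5$ with an integer $l\geq0$. Let $h_+(w)=\sqrt wH_\nu^{(1)}(w)$ and $h_-(w)=\sqrt wH_\nu^{(2)}(w)$ with the Hankel functions $H_\nu^{(j)}$, and let $\sigma(w)=(1-\nu^2/w^2)^{1/2}$. We recall the Debye asymptotics
\begin{equation}\label{eq:debye}
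\ell_\pm(w):=h_\pm'(w)/h_\pm(w)=\pm i\sigma(w)+O(1/w_0)\qquad\text{for}\ \re w\geq w_0 \,.
\end{equation}
To see that they are uniform, note that $\pm i\sigma+\mu$ solves the Riccati equation $\ell'+\ell^2=-\sigma^2-1/(4w^2)$ if
$$
\mu(w)=\int_0^{\pm i\infty}e^{\pm2iv}B(w+v)\,dv \,,\qquad B=\pm i\sigma'+\frac1{4w^2}\pm2i(\sigma-1)\mu+\mu^2 \,.
$$
Since $|\sigma-1|\leq1/25$ and $\sigma'=O(1/w_0)$, the contraction principle gives an analytic solution $\mu=O(1/w_0)$. The corresponding solution of the linear equation has no zeroes and decays as $\im w\to\pm\infty$, so it is a multiple of $h_\pm$.

\emph{Step 2.} Let $|\kappa-\sqrt\lambda|\leq\varrho:=\eta t/(10\sqrt\lambda)$ and $k=(\kappa^2+is)^{1/2}$. Then $k^2$ lies in the disk of the lemma, $\im k>0$, and $\re\kappa,\re k\geq\sqrt\lambda/2$. In the sector of angular momentum $l$, the regular solution inside the ball is $(h_++h_-)(\kappa|x|)$ and the decaying solution outside is $h_+(k|x|)$, up to a factor $|x|^{-(d-1)/2}$. Thus $k^2$ is an eigenvalue if
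\begin{equation}\label{eq:match}
\frac{h_+(\kappa R)}{h_-(\kappa R)}=T(\kappa):=\frac{k\ell_+(kR)-\kappa\ell_-(\kappa R)}{\kappa\ell_+(\kappa R)-k\ell_+(kR)} \,.
\end{equation}
The numbers $k\sigma(kR)$ and $\kappa\sigma(\kappa R)$ have a sum of modulus $\asymp\sqrt\lambda$, and their squares differ by $is$. Since $1/R=o(t/\sqrt\Lambda)$, \eqref{eq:debye} shows that $|T|\asymp\lambda/t$. In particular, the harmonic function $\ln|T|$ has bounded oscillation, so $|T'/T|\leq C/\varrho$ for $|\kappa-\sqrt\lambda|\leq\varrho/2$. In this smaller disk choose an analytic branch of
$$
\Psi(\kappa):=\frac1{2i}\ln\frac{h_+(\kappa R)}{h_-(\kappa R)\,T(\kappa)} \,.
$$
Since $R\varrho\geq ct^{1-\theta}$, \eqref{eq:debye} gives $|\Psi'-R|\leq R/2$ for small $t$. By Rouch\'e's theorem, $\Psi$ attains every value at distance less than $R\varrho/4$ from $\Psi(\sqrt\lambda)$. As $|h_+|=|h_-|$ on the real axis, $|\im\Psi(\sqrt\lambda)|\leq C\ln(1/t)=o(R\varrho)$. Hence $\Psi$ attains at least $cR\varrho$ values in $\pi\Z$, and \eqref{eq:match} has at least that many solutions. The spherical harmonics with $\nu\leq w_0/5$ span a space of dimension at least $c(\sqrt\lambda R)^{d-1}$. Multiplying these two numbers we obtain the lemma.
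\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Assume (ii). For large $j$ we have $|E_j'-E_j|\leq\delta(E_j)/2$. If $E_j$ lies in the cell $(t,m)$, then $E_j'$ lies in one of a bounded number of cells $(t',m')$ with $t'\in\{t/2,t,2t\}$ and $m'\asymp m$. So (i) follows from Theorem \ref{main2}.

Now assume (i). Let $\Lambda=\sup_j|E_j|$ and fix $1<\theta<p/d$. The parts $Z^t$ of $Z$ in $\{t\leq\delta<2t\}$ are finite, and the numbers $c_t:=t^\gamma M_t(Z)+t^{p-\theta d}$ are summable over $t\in2^\Z$, $t\leq1$. We claim that for each $\eta\in(0,1)$ and all $t\leq t_0(\eta)$ there are finitely many potentials, with $\sum_i\|V_i\|_p^p\leq C_\eta c_t$, whose eigenvalues taken together contain $Z^t$ up to displacements of at most $2\eta t$.

At most $CM_t(Z)$ points of $Z^t$ satisfy $|E|<100t$. By \eqref{eq:single} and scaling, each is an eigenvalue for a potential with $\|V\|_p^p\leq Ct^\gamma$. For the other points we round $\re E$ down to some $\lambda\in\eta t\Z$ and $|\im E|$ down to some $s\in t+\eta t\Z$. Each of the points $\lambda\pm is$ is obtained at most $CM_t(Z)(\lambda/t)^{d/2-1}$ times, and the disks of radius $\eta t/4$ around these points are disjoint. By Lemma \ref{ball} it suffices to take, for each sign and each of the at most $2/\eta$ values of $s$,
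$$
\big\lceil C_\eta\,M_t(Z)\,t^{-d/2}R^{-d}\big\rceil
$$
copies of $\pm is1_{\{|x|<R\}}$, where $R=t^{-\theta}$. Each copy has $\|V\|_p^p\leq Ct^pR^d$, and the claim follows.

Since $\sum_tc_t<\infty$, we can choose $\eta(t)\to0$ so slowly as $t\to0$ that $t\leq t_0(\eta(t))$ for all small $t$ and $\sum_tC_{\eta(t)}c_t<\infty$. For the finitely many points of $Z$ that belong to the remaining $t$ we use \eqref{eq:single}. We apply Proposition \ref{super} to all these potentials, allowing a further displacement $\eta(t)t$ for the points coming from $Z^t$. This gives $|E_j'-E_j|\leq3\eta(t)\,\delta(E_j)$ for $E_j\in Z^t$ and small $t$, which proves (ii).
\end{proof}


\appendix

\section{Determinants of distant potentials}\label{sec:app}

\begin{proof}[Proof of Lemma \ref{far}]
Fix $z\in\Omega$. The operator associated with $V_1+V_2(\cdot-a)$ is $K_1+K_2$, where $K_1=K_{V_1}(z)$, $K_2=\tau_aK_{V_2}(z)\tau_a^*$ and $\tau_a$ is the translation by $a$. Since $\tau_a\to0$ weakly, approximation by finite rank operators shows that $K_1K_2\to0$ and $K_2K_1\to0$ in $\mathfrak S^{r/2}$. By H\"older's inequality, every product of at least $r$ factors $K_1,K_2$ in which both occur tends to zero in trace norm.

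We have $\det_r(1+K)=\det(1+\Phi(K))$ with an entire function $\Phi$ that vanishes to order $r$ at the origin \cite[Ch.~9]{Si}. Expanding $\Phi$ in a power series and using dominated convergence, we see that
$$
1+\Phi(K_1+K_2)-(1+\Phi(K_1))(1+\Phi(K_2))\to0
$$
in trace norm. The determinant is Lipschitz continuous on bounded subsets of $\mathfrak S^1$, so the asserted convergence holds pointwise. By \eqref{eq:kss} the determinants are locally bounded in $z$, $V_1$ and $V_2$, uniformly in $a$. Vitali's theorem gives locally uniform convergence.
\end{proof}


\end{document}
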